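\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\title{Jakobson's Theorem at every parameter and every scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent {\sc Proof.} }
\newcommand{\qed}{\hspace*{\fill}$\square$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\De}{\Delta}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\md}{mod}

\begin{document}
\maketitle

\begin{abstract}
A parameter of the real quadratic family is stochastic if the map has an
absolutely continuous invariant measure. Stochastic parameters are known to
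have positive density at certain special bifurcations, among them Misiurewicz
parameters and saddle-nodes. We prove that they have positive density at every
point of their closure, uniformly over all points and all scales. Moreover, in
any interval of radius $r$ centered at such a point, a definite proportion of
the parameters is stochastic with Lyapunov exponent at least a constant times a
fixed power of $r$. At all non-renormalizable parameters, and at the endpoints
of all maximal periodic windows, this power can be taken to be $1/2$, the
Pomeau--Manneville exponent. At the Feigenbaum point the same estimate gives the
Huberman--Rudnick law. The density statement extends to analytic families of
unimodal maps, outside a countable set of parameters.
\end{abstract}

\section{Introduction}

\subsection{Background}

Jakobson \cite{J} proved that the maps $f_c(x)=x^2+c$ have absolutely
continuous invariant measures for a set of parameters of positive measure. His
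argument, like that of Benedicks and Carleson \cite{BC}, works near one
parameter whose critical point is eventually periodic, and shows that such
measures prevail near it. Tsujii \cite{T} and Gao and Shen \cite{GS} obtained
the same conclusion under weaker conditions on the initial map. All these
conditions ask for expansion along the critical orbit.

At a saddle-node bifurcation there is no such expansion. D\'{\i}az, Rocha and
Viana \cite{DRV} found that stochastic parameters nevertheless have positive
density there. Costa \cite{Co} and Homburg and Young \cite{HY} produced sets of
positive density for which the invariant measure has the largest possible
support. Homburg and Young also showed that, along their set, chaotic bursts
occur with a frequency of the order of the square root of the distance to the
bifurcation, as Pomeau and Manneville \cite{PM} had predicted. The constants in
these results depend on the bifurcation.

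On the global side, Lyubich \cite{L4} proved that almost every quadratic map is
regular or stochastic, and Avila and Moreira \cite{AM1} proved that almost every
stochastic one satisfies the Collet--Eckmann condition. These theorems do not
say what is seen near a given bifurcation. The saddle-nodes, the infinitely
renormalizable parameters and the other non-stochastic limits of stochastic
parameters form a null set, about which Lebesgue's density theorem is silent.

In this article we bound from below, at all bifurcations at once, both the
probability of chaos and its strength. Our starting point is Lyubich's work on
the parapuzzle and on renormalization \cite{L1,L2,L4}. As noted in \cite{L2},
the parapuzzle estimates, with a criterion of Martens and Nowicki \cite{MN},
give a proof of Jakobson's theorem. We pass from parapuzzle pieces to arbitrary
intervals by a short covering argument. The bound for the Lyapunov exponent
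needs further ideas and takes up most of the paper. One step in it,
Proposition~\ref{bottom}, adapts an argument of Bruin, Rivera-Letelier, Shen and
van Strien \cite{BRSS}.

\subsection{Definitions and statement of main results}

Let $m$ be Lebesgue measure. Write $\Sc$ for the set of $c\in[-2,1/4]$ such that
$f_c$ has an absolutely continuous invariant probability measure $\nu_c$. For
$c\in\Sc$ let
$$
\la(c)=\int\log|f_c'|\,d\nu_c .
$$
This is the Lyapunov exponent of almost every bounded orbit, and also the
entropy of $\nu_c$.

\begin{main}\label{A}
There are constants $\ka,\theta>0$ such that for every $c_0$ in the closure of
$\Sc$ and every $0<r\le1$,
$$
m\bigl\{c\in\Sc:\ |c-c_0|\le r,\ \ \la(c)\ge\ka r^\theta\bigr\}\ \ge\ \ka r .
$$
\end{main}

Nothing is assumed about $f_{c_0}$. It may be parabolic, or infinitely
renormalizable of any combinatorial type, or have no physical measure. In
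particular the closure of $\Sc$ is a homogeneous set in the sense of Carleson
\cite{Ca}.

The second result gives a precise exponent. A \emph{window} $W$ of period
$p=p(W)$ is the real trace of a real copy of the Mandelbrot set of that period.
For $c\in W$, the iterate $f_c^p$ restricts to a unimodal map of an interval
around $0$, the \emph{renormalization}. It is hybrid equivalent to
$f_{\sigma_W(c)}$, and $\sigma_W:W\to[-2,1/4]$ is an increasing homeomorphism.
The points of $W$ sent to $-2$, $0$ and $1/4$ are its \emph{tip}, \emph{center}
and \emph{cusp}. We count $[-2,1/4]$ as a window of period one. The largest of
the other windows, with respect to inclusion, are called \emph{maximal}. One of
them is the window $[d,-3/4]$ of period two, where $d=-1.543\ldots$. Let
$$
\Nc=[-2,d]\setminus\bigcup\{\operatorname{int}W:\ W\text{ is a maximal window}\}.
$$
Thus $\Nc$ consists of the non-renormalizable parameters in $[-2,d]$, the tips of
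the maximal windows, and the saddle-nodes at which maximal windows open. Put
$I(a,s)=[a-s,a+s]\cap[-2,d]$.

\begin{main}\label{B}
There is $\ka>0$ with the following property. Let $W$ be a window of period $p$,
let $a\in\Nc$ and $0<s\le1$, and put $J=\sigma_W^{-1}(I(a,s))$. Then $J$ contains
a set of measure at least $\ka\,m(J)$ of stochastic parameters $c$ that lie in no
smaller window than $W$ and satisfy
$$
\la(c)\ \ge\ \ka\,\frac{\sqrt s}{p}.
$$
\end{main}

Two cases deserve comment. First take $p=1$. Then Theorem~\ref{A} holds with
$\theta=1/2$ at every point of $\Nc$, and the measures obtained are supported on
the whole interval $[f_c(0),f_c^2(0)]$. For the quadratic family this gives the
positive density theorem of \cite{HY}, with a constant that is the same for all
saddle-nodes. It also shows that the square root rate of intermittency is a lower
bound for the onset of chaos at every non-renormalizable bifurcation.

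Next take $s=1$, and let $W$ be the window of period $2^n$ containing the
Feigenbaum point $c_F$. The topological entropy in $W$ is at most $2^{-n}\log2$.
Hence $\la(c)\asymp2^{-n}$ on a definite part of $J$, uniformly in $n$. By
Feigenbaum scaling \cite{L3} this says that
$\la(c)\asymp|c-c_F|^{\log2/\log\delta}$, where $\delta=4.669\ldots$, which is
the law of Huberman and Rudnick \cite{HR}.

We do not prove a matching upper bound at saddle-nodes, and the constant $\theta$
in Theorem~\ref{A} is not explicit. The density statement, without the bound on
exponents, carries over to other families.

\begin{main}\label{C}
Let $\{f_t\}$ be a real analytic one parameter family of even unimodal maps, with
negative Schwarzian derivative and non-degenerate critical point, not contained
in a single hybrid class. There is an open set of parameters, with countable
complement, such that for each compact interval $J$ in it there is $\ka>0$ with
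the following property. If $t_0$ is in the closure of the stochastic parameters
and $[t_0-r,t_0+r]\subset J$, then the Collet--Eckmann parameters in
$[t_0-r,t_0+r]$ have measure at least $\ka r$.
\end{main}

The exceptional set may contain the saddle-nodes of the family. At those that
unfold generically, positive density is known from \cite{DRV,HY}.

The exponent is estimated through the integrals
$P(b)=\int\log^+(b/|x|)\,d\nu_c$. The quantity $\la+P(b)$ is bounded below when
$b$ is large, and is comparable to $\la$ once $b$ is below the last central
return of the critical orbit. We follow it down the principal nest. A non-central
return costs a constant factor. A cascade of central returns costs at most the
inverse square root of the relative distance from $c$ to a nearby window. These
relative distances multiply telescopically, and the rapid shrinking of the
parapuzzle absorbs the constants. The argument also shows that a maximal window
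of period $q$ has length $O(q^{-2})$, see Proposition~\ref{period}.

\section{Periodic windows: renormalization and the parapuzzle}\label{s2}

This section collects the results that we quote. The letters $C$ and $\ka$ denote
positive absolute constants, unless stated otherwise, and their values may change
from line to line. If $h$ is $K$-quasisymmetric on an interval $J$ and $I$ is a
subinterval, then
\begin{equation}\label{qs}
\ka\Bigl(\frac{|I|}{|J|}\Bigr)^{1/\tau}\le\frac{|h(I)|}{|h(J)|}
\le C\Bigl(\frac{|I|}{|J|}\Bigr)^{\tau},
\end{equation}
where $\ka$, $C$ and $\tau>0$ depend only on $K$.

For $c\in\Sc$, the measure $\nu_c$ is unique and ergodic, $\la(c)>0$, and almost
every bounded orbit is equidistributed with respect to $\nu_c$. Its support is the
cycle of intervals belonging to the last renormalization. See
\cite[Chapter~V]{MS}.

\begin{theorem}[\cite{L4,AM1,Sa}]\label{ae}
Almost every $c\in[-2,1/4]$ for which $f_c$ has no attracting cycle is
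stochastic, and has a recurrent critical point.
\end{theorem}

\begin{theorem}\label{ren}
There is a constant $K$ such that for every window $W$ the following hold.
\begin{itemize}
\item[(a)] The map $\sigma_W^{-1}$ is $K$-quasisymmetric on $[-2,0]$.
\item[(b)] If $\sigma_W(c)\le d$, the renormalization of $f_c$ has a
quadratic-like extension of modulus at least $1/K$. On its invariant interval it
is conjugate to $f_{\sigma_W(c)}$ by an odd $K$-quasisymmetric map.
\end{itemize}
\end{theorem}

Part (a) is Theorem~1.5 in the arXiv version of \cite{L4}. Part (b) combines the
complex bounds \cite{LS,LY} (see \cite[Theorem~5.6]{L3}) with the Straightening
Theorem \cite{DH}.

Let $f=f_c$. A \emph{pull-back} of order $n$ of an open interval $B$ is a
component $Y$ of $f^{-n}(B)$. It determines a chain $Y=Y_0,\dots,Y_n=B$, where
$Y_i$ is the pull-back of order $n-i$ containing $f^i(Y)$. We call $Y$
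\emph{simple} if none of $Y_1,\dots,Y_{n-1}$ contains $0$. In that case either
$0\notin Y$ and $f^n:Y\to B$ is a diffeomorphism, or $Y=(-y,y)$ and
$f^n(x)=\psi(x^2)$. Here $\psi$ is a diffeomorphism with non-positive Schwarzian
derivative from an interval $(-y',y^2)$ onto $B$.

An interval $T=(-b,b)$ is \emph{nice} if the orbit of $b$ never enters it. The
components of the domain of the first return map to $T$ are the \emph{return
domains}. They are simple pull-backs of $T$, and every pull-back of $T$ of
positive order that meets $T$ lies in one of them. The return domain containing
$0$, if there is one, is \emph{central}. Put $T^0=T$, and let
$T^{k+1}=(-b_{k+1},b_{k+1})$ be the central domain of $T^k$.

Let $g:T^1\to T^0$ be the return map. Conjugating by $x\mapsto-x$ if necessary,
we always assume that $g$ has a minimum at $0$, and we write $v=g(0)$. The
\emph{length of the cascade} of $T$ is the least $N\ge1$ with $v\notin T^N$. For
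$k<N$ we have $T^{k+1}=g^{-1}(T^k)$. A cascade with $2\le N<\infty$ is of
\emph{saddle-node type} if $v>0$, and of \emph{Ulam--Neumann type} if $v<0$.

The next theorem is Lyubich's parapuzzle theorem, restricted to the pieces that
meet the real line. The construction is in \cite[\S3]{L2}. The parameter moduli
are given by Theorem~A and \S4 of \cite{L2}, and the dynamical moduli by
Theorems~I and III of \cite{L1}. The constant $B$ depends only on a Misiurewicz
wake, and $[-2,d)$ lies in a single wake \cite[\S5]{L2}.

\begin{theorem}[Lyubich]\label{para}
For each $l\ge1$ there is a family of disjoint real symmetric Jordan domains, the
\emph{pieces of level $l$}, whose real traces are intervals in $(-2,d)$. Each
piece of level $l+1$ lies in a piece of level $l$, and is called its
\emph{child}. The following hold for each piece $\De$ of level $l$.
\begin{itemize}
\item[(P1)] There is a proper holomorphic family of quadratic-like maps
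$g_w=f_w^q:V_w\to U_w$, $w\in\De$, with winding number one. Its connectedness
locus $M(\De)$ is a copy of the Mandelbrot set, whose real trace $W(\De)$ is a
maximal window of period $q$. Every maximal window other than $[d,-3/4]$ arises
in this way.
\item[(P2)] The function $g_w(0)$ has just one zero, which is simple, at the
center of $W(\De)$. The set $\Pi(\De)=\{w:g_w(0)\in V_w\}$ is a Jordan domain
containing $M(\De)$. The curve $\partial V_w$ moves holomorphically over $\De$,
and $g_w(0)$ meets each leaf of this motion once, at a point of
$\partial\Pi(\De)$.
\item[(P3)] Each child of $\De$ is disjoint from $M(\De)$, and is either contained
in $\Pi(\De)$ or disjoint from it. A real parameter in $[-2,d]$ that lies in no
maximal window, and in only finitely many pieces, has a non-recurrent critical
point.
\item[(P4)] For real $c\in\De$, the interval $T=U_c\cap\R$ is nice,
$T^1=V_c\cap\R$, and $g_c$ is the return map on $T^1$. If $c$ lies in a child of
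$\De$, the cascade of $T$ has finite length $N$, and $T^N$ is the nice interval
attached to the child. If $l=1$, then
$T=\{x:|x|<|\alpha|,\ f_c^2(x)>|\alpha|\}$, where $\alpha$ is the negative fixed
point of $f_c$.
\item[(P5)] There is an absolute constant $B>0$ such that
$\md(\De\setminus\overline X)\ge Bl$ whenever $X$ is $\Pi(\De)$ or a child of
$\De$, and $\md(U_c\setminus\overline V_c)\ge Bl$ for real $c\in\De$.
\end{itemize}
\end{theorem}

By (P5), if $X$ is $\Pi(\De)$ or a child of $\De$, then
\begin{equation}\label{inside}
\diam X\le\ep_l\,\dist(X,\partial\De),\qquad\ep_l=Ce^{-\ka l}.
\end{equation}
In the same way, the intervals in (P4) satisfy
\begin{equation}\label{ratio}
b_0/b_1\ge\max\{1+\ka,\ \ka e^{\ka l}\}.
\end{equation}
We call $l$ a \emph{central level} of $c$ if $c\in\Pi(\De)$ for a piece $\De$ of
level $l$. This means that the cascade in (P4) has length at least two.

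\section{Periodic windows: local analysis}\label{s3}

Fix a piece $\De$, and write $\Pi=\Pi(\De)$ and $W=W(\De)$. Let $c_*$ be the
center of $W$ and $c_+$ its cusp. We bound the depth of the cascade at a real
parameter $c\in\Pi\setminus W$ in terms of
\begin{equation}\label{Gamma}
\Gamma(c)=\Bigl(\frac{\diam\Pi}{\dist(c,W)}\Bigr)^{1/2}\ \ge1 .
\end{equation}

\begin{lem}\label{schottky}
Let $\Omega$ be a Jordan domain and $X\subset\Omega$ a closed Jordan disk with
$\md(\Omega\setminus X)\ge\mu>0$. Let $\phi$ be holomorphic on $\Omega$, with
exactly one zero $z_0$, which is simple. Suppose that $\phi$ takes the value $1$,
and that $\phi^{-1}\{0,1\}\subset X$. Then
$$
|\phi(z)|\ge\ka(\mu)\,\frac{|z-z_0|}{\diam X}\qquad\text{for }z\in X .
$$
\end{lem}

\pf Let $\zeta$ map $\Omega$ conformally onto the unit disk, with $\zeta(z_0)=0$.
Then $\max_X|\zeta|\le s_0$ for some $s_0=s_0(\mu)<1$. After shrinking $\Omega$
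and rescaling $\zeta$, we may assume equality. Koebe's theorem then gives
$|\zeta(z)|\asymp|z-z_0|/\diam X$ on $X$.

By the maximum principle, $|\phi|\ge1$ at some point of the circle
$|\zeta|=(1+s_0)/2$. In the annulus $s_0<|\zeta|<1$ the holomorphic function
$1/\phi$ omits $0$ and $1$. Schottky's theorem therefore bounds $|1/\phi|$ on the
whole circle by a constant depending only on $s_0$. The function $\zeta/\phi$ is
holomorphic, so the same bound holds for it inside the circle. \qed

\begin{prop}\label{phase}
Let $c\in\Pi$ be real, and let $\rho$ be the multiplier of either fixed point of
$g_c:V_c\to U_c$. Then
$$
\frac{|v|}{b_1}\ge\ka\,\frac{|c-c_*|}{\diam\Pi},\qquad\qquad
|1-\rho|\ge\ka\Bigl(\frac{|c-c_+|}{\diam\Pi}\Bigr)^{1/2}.
$$
\end{prop}

\pf The endpoint $b_1$ of $T^1$ is a preimage of $\alpha$ lying on
$\partial V_c$. It continues to a holomorphic function $b_1(w)\neq0$ on $\De$. By
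(P2) and (P5), Lemma~\ref{schottky} applies to $\phi(w)=g_w(0)/b_1(w)$ with
$X=\overline\Pi$. This proves the first inequality.

The two fixed points of $g_w$ coincide only for $w=c_+$. For real $w$ just inside
$W$ they are real. For real $w$ just outside $W$ they are not, since a real fixed
point near the parabolic one would bound an invariant interval containing $0$.
Hence they are interchanged when $w$ goes around $c_+$. So there is a holomorphic
function $z(t)$ on $\Omega=\{t:c_++t^2\in\De\}$ such that $z(t)$ and $z(-t)$ are
the fixed points of $g_{c_++t^2}$. Let $\rho(t)$ be the multiplier of $z(t)$, and
let $X=\{t:c_++t^2\in\overline\Pi\}$. Then $\md(\Omega\setminus X)\ge B/2$ and
$\diam X\le2\sqrt{\diam\Pi}$.

By (P2), the function $\rho$ has exactly one zero, which is simple. Outside $X$
the Julia set of $g_w$ is disconnected, so $|\rho|>1$ there. By Rouch\'e's
theorem $1-\rho$ has exactly one zero counted with multiplicity, namely $t=0$.
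Now apply Lemma~\ref{schottky} to $\phi=1-\rho$. \qed

\begin{prop}\label{length}
Let $c\in\Pi\setminus W$ be real. Then $1+\log(b_1/|v|)\le C\,\Gamma(c)$. If the
cascade is of saddle-node type, then also $N\le C\,\Gamma(c)$.
\end{prop}

\pf The first claim follows from Proposition~\ref{phase}, since
$\dist(c,W)\le|c-c_*|$.

Suppose that $v>0$. Then $g=g_c$ has no real fixed point, and $g(x)>|x|$ on $T^1$.
Write $g(z)=\psi(z^2)$, where $\psi$ is univalent with image $U_c$, and conjugate
by a dilation so that $\psi'(0)=1$. By (P5), $T^1$ has bounded hyperbolic
diameter in $U_c$ and lies at distance at least $\ka b_1$ from $\partial U_c$.
The map $\psi$ sends $[0,b_2^2]$ onto $[v,b_1]$. By Koebe's theorem it is defined
on the complex $\ka b_1$-neighborhood of $[0,b_2^2]$, and $|\psi'|\asymp1$ there.
In particular $b_1^2\ge\ka b_1$, so $b_1\ge\ka$.

The points $g^k(0)$, $1\le k\le N-2$, form an increasing sequence in $[v,b_2]$.
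Fix an absolute constant $C_0$ such that $g(x)\ge2x$ for $C_0\le x\le b_2$. At
most $1+\log_2(b_1/v)$ of the points exceed $C_0$. It remains to count those in
$J=[0,\min\{C_0,b_2\}]$. Put $\varepsilon=\min_J(g(x)-x)$. The count is at most
$1+C_0/\varepsilon$, so we may assume that $\varepsilon$ is smaller than a
suitable absolute constant.

On a complex $\ka$-neighborhood of $J$, contained in $V_c$, the map $g$ is
holomorphic and bounded by an absolute constant. Consider a limit $G$ of such
maps with $\varepsilon\to0$. It satisfies $G(x)\ge x$ on a real neighborhood of
the limit interval. For $x>0$ it has $G'>0$ and strictly negative Schwarzian
derivative. At a real fixed point of $G$ we have $G'=1$ and $G''\ge0$. In fact
$G''>0$, because otherwise $G'''<0$ there, contradicting $G(x)\ge x$. There is
only one such fixed point, since between two of them $G'$ would have a positive
local minimum.

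By compactness, if $\varepsilon$ is small enough, $g(x)-x$ has a local minimum
$\varepsilon'\in(0,\varepsilon]$ at a point $x_*$ in or near $J$, with
$g''(x_*)\ge\ka$, and
$$
g(x)-x\ge\varepsilon'+\ka(x-x_*)^2\qquad\text{for }x\in J .
$$
Hence an orbit spends at most $C/\sqrt{\varepsilon'}$ iterates in $J$. By
Rouch\'e's theorem, $g$ has a fixed point in $V_c$ within $C\sqrt{\varepsilon'}$
of $x_*$, and its multiplier satisfies $|1-\rho|\le C\sqrt{\varepsilon'}$. So the
count is at most $C/|1-\rho|$, which is at most $C\,\Gamma(c)$ by
Proposition~\ref{phase}. \qed

\section{Parameter values with few central returns}\label{s4}

In this section a piece is identified with its real trace. Let $h$ be a
$K$-quasisymmetric embedding of $[-2,d]$ into $\R$, and put $m_h(A)=m(h(A))$.
Constants may depend on $K$. By (\ref{qs}) and (\ref{inside}) there is a summable
sequence $(\eta_l)$ with the following property. If $\De$ has level $l$ and $X$ is
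$\Pi(\De)$ or a child of $\De$, then
\begin{equation}\label{eta}
m_h(X)\le\eta_l\,m_h(Y)\qquad\text{for both components $Y$ of }\De\setminus X .
\end{equation}
Let $\Gc_l$ be the set of parameters in $[-2,d]$ that have no central level
$\ge l$. An \emph{end segment} of a piece is a subinterval that shares an endpoint
with it. The piece itself is allowed.

\begin{lem}\label{end}
If $I$ is an end segment of a piece $\De$ of level $l$, then
$m_h(I\cap\Gc_l)\ge\ka\,m_h(I)$.
\end{lem}

\pf First let $I=\De$. Remove $\Pi(\De)$, then the sets $\Pi(\De')$ for the
remaining children $\De'$, and so on. By (P3), each stage leaves a union of whole
pieces of the next level and of points that lie in no further piece. By
(\ref{eta}), the stage of level $k$ keeps a fraction at least $(1+\eta_k)^{-1}$ of
the measure. The product of these fractions over all $k\ge1$ is positive.

Now let $I$ be a proper end segment. If its inner endpoint lies in $\Pi(\De)$, or
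in a child outside $\Pi(\De)$, remove that set from $I$. By (\ref{eta}) this keeps
a fraction at least $(1+\eta_l)^{-1}$. If what is left contains $\Pi(\De)$, remove
$\Pi(\De)$, which again keeps such a fraction. The remainder is disjoint from
$\Pi(\De)$ and consists of whole children and of points in no child. Apply the
first case to these children. \qed

\begin{prop}\label{cover}
Let $a\in\Nc$, $0<s\le1$ and $I=I(a,s)$. There is a Borel set $G\subset I\cap\Nc$
with $m_h(G)\ge\ka\,m_h(I)$ such that each $c\in G$ has only finitely many central
levels, and
$$
\dist(c,W(\De))\ge\ka s\qquad\text{whenever }c\in\Pi(\De).
$$
\end{prop}

\pf By (\ref{inside}), only finitely many pieces contain $I$. Let $\De$ be the
smallest, let $l$ be its level, and put $W=W(\De)$. If no piece contains $I$, put
$l=0$ and $W=\emptyset$.

If $l\ge1$, then $I\subset(-2,d)$, so $a$ is the midpoint of $I$. As $a$ is not
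interior to $W$, the set $I\setminus W$ contains one open half of $I$. Thus in all
cases $m_h(I\setminus W)\ge\ka\,m_h(I)$.

No piece of level $l+1$ contains $I$. So each such piece that meets $I$ does so in
an end segment, and it is disjoint from $W$. Points of $I$ in no such piece belong
to $\Gc_{l+1}$. Lemma~\ref{end} gives
$$
m_h\bigl((I\setminus W)\cap\Gc_{l+1}\bigr)\ge\ka\,m_h(I).
$$
Discard from this set the points within $\varepsilon|I|$ of an endpoint of $I$ or
of $W$. By (\ref{qs}) their measure is at most $C\varepsilon^\tau m_h(I)$. For a
small fixed $\varepsilon$, the remaining set $G$ still has a definite proportion
of the measure.

Let $c\in G$. Its central levels are at most $l$. If $c$ lies in a piece $\De'$ of
level less than $l$, then $W(\De')$ is disjoint from $\De\supset I$ by (P3). So
the window of every piece of level at most $l$ containing $c$ is at distance at
least $\varepsilon|I|\ge\ka s$ from $c$. Since $W(\De')\subset\Pi(\De')$ for every
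piece $\De'$, it also follows that $c\in\Nc$. \qed

\section{Lyapunov exponents}\label{s5}

Let $f=f_c$, and let $\nu$ be an ergodic invariant probability measure with
$\la=\int\log|f'|\,d\nu\ge0$. Then $\log|x|$ is integrable. Put
$$
P(b)=\int\log^+\frac b{|x|}\,d\nu(x),
$$
an increasing function of $b$. We assume that $\nu$ gives positive mass to each
nice interval under consideration, and no mass to the preimages of its endpoints.
This will hold in both applications, where $\nu$ is either $\nu_c$ or the measure
on a periodic orbit.

\subsection{Expansion for return maps}

The Poincar\'e density of an interval $I=(x_-,x_+)$ is
$$
\omega_I(x)=\frac1{x-x_-}+\frac1{x_+-x}.
$$
It increases when $I$ is made smaller. A diffeomorphism $\psi:I\to I'$ with
non-positive Schwarzian derivative satisfies
$|\psi'|\,\omega_{I'}\circ\psi\ge\omega_I$, see \cite[Chapter~IV]{MS}.

\begin{lem}\label{branch}
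Let $Y\subset T=(-b,b)$ be a simple pull-back of $T$ of order $n\ge1$. For
$x\in Y\setminus\{0\}$,
$$
\frac{|Df^n(x)|\,\omega_T(f^n(x))}{\omega_T(x)}\ \ge\
\begin{cases}
\sqrt{b/|x|}&\text{if }0\notin Y,\\[2pt]
b|x|/y^2&\text{if }Y=(-y,y).
\end{cases}
$$
\end{lem}

\pf We may assume $x>0$. Note that $\omega_T(x)=2b/(b^2-x^2)$. In the first case
$Y\subset(0,b)$, so the left side is at least
$\omega_{(0,b)}(x)/\omega_T(x)=(b+x)/(2x)\ge\sqrt{b/x}$. In the second case
$f^n(x)=\psi(x^2)$, and $y^2$ is an endpoint of the domain of $\psi$. So the left
side is at least
$$
\frac{2x}{y^2-x^2}\cdot\frac{b^2-x^2}{2b}\ \ge\ \frac{bx}{y^2}.
$$
\qed

Let $T=(-b_0,b_0)$ be a nice interval to which $0$ returns, let $R$ be its first
return map, and put
$$
\varphi(x)=\log\frac{|R'(x)|\,\omega_T(R(x))}{\omega_T(x)}.
$$
Lemma~\ref{branch} bounds $\varphi$ from below by an integrable function, and
$\int_T\log|R'|\,d\nu=\la$ by Kac's formula. The difference
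$\varphi-\log|R'|$ is a coboundary with integrable negative part. By recurrence,
its Birkhoff averages tend to zero along a subsequence, so its integral vanishes.
Thus
\begin{equation}\label{kac}
\int_T\varphi\,d\nu=\la .
\end{equation}
On $T\setminus T^1$ we have $\varphi\ge\frac12\log(b_0/|x|)\ge0$. On $T^1$ we have
$$
\varphi\ \ge\ \log\frac{b_0}{|x|}-2\log\frac{b_1}{|x|}
\ =\ \log\frac{b_0}{b_1}-\log\frac{b_1}{|x|}.
$$
Integrating the two forms of this bound gives the following lemma.

\begin{lem}\label{step}
We have
$$
P(b_0)\le2\la+4P(b_1)\qquad\text{and}\qquad
\nu(T^1)\log\frac{b_0}{b_1}\le\la+P(b_1).
$$
\end{lem}

\subsection{Central cascades}

Repeated use of Lemma~\ref{step} would lose a factor $4^N$ in a cascade of length
$N$. The next two lemmas lose much less.

\begin{lem}\label{sn}
If the cascade of $T$ is of saddle-node type, then
$$
P(b_0)\le(N+1)\bigl(2\la+4P(b_N)\bigr).
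$$
\end{lem}

\pf On $T^1$ we have $g(x)>|x|$. The map $g$ sends $T^k\setminus T^{k+1}$ into
$T^{k-1}\setminus T^k$ for $1\le k<N$, and it sends $T^N$ into
$T^{N-1}\setminus T^N$. Divide the visits of a $\nu$-typical orbit to $T$ into
blocks, ending a block at each visit to $T\setminus T^1$. A block has at most
$N+1$ points, and its first point $x$ is the closest to $0$.

Pull $T$ back along the orbit, from the first point of the next block to $x$. This
gives a non-central return domain, followed by at most $N$ pull-backs under $g$.
For $k<N$, the $k$-th of these lies in $T^k\setminus T^{k+1}$. So the resulting
pull-back $Y\ni x$ is simple, and if it contains $0$ then $Y\subset T^N$. By
Lemma~\ref{branch}, the sum of $\varphi$ over the block is at least
$\frac12\log(b_0/|x|)-2\log^+(b_N/|x|)$. Therefore
$$
\sum_{x'\text{ in the block}}\log\frac{b_0}{|x'|}\ \le\
(N+1)\sum_{x'\text{ in the block}}
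\Bigl(2\varphi(x')+4\log^+\frac{b_N}{|x'|}\Bigr).
$$
Average along the orbit and use (\ref{kac}). \qed

\begin{lem}\label{un}
If the cascade of $T$ is of Ulam--Neumann type and $b_0\ge(1+\ka_0)b_1$, then
$$
P(b_0)\le C\Bigl(1+\log\frac{b_1}{|v|}\Bigr)\bigl(\la+P(b_N)\bigr),
$$
where $C$ depends only on $\ka_0>0$.
\end{lem}

\pf Let $\beta>0$ be the largest fixed point of $g$. It lies in $T^N$. Take
$0<x<b_1$ and put $y=g(x)$. Since $g(x)=\psi(x^2)$ and $\psi$ maps $(0,b_1^2)$
onto $(v,b_0)$,
$$
g'(x)\,\omega_{(v,b_0)}(y)\ \ge\ \frac{2b_1^2}{x(b_1^2-x^2)}
\ \ge\ \frac{2b_0^2}{x(b_0^2-x^2)}.
$$
Multiplying by $\omega_T(y)/\bigl(\omega_{(v,b_0)}(y)\,\omega_T(x)\bigr)$ gives
\begin{equation}\label{exact}
e^{\varphi(x)}\ \ge\ \frac{2b_0}{b_0+y}\cdot\frac{b_0(y-v)}{x(b_0-v)}.
\end{equation}
The right side increases with $y$. Also, $b_0(u-v)\ge u(b_0-v)$ for
$0<u\le b_0$, because $v<0$.

If $x\ge\beta$, then $y\ge x$, and (\ref{exact}) gives
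$e^{\varphi(x)}\ge2b_0/(b_0+b_1)$.

Suppose $x<\beta$. The image $[v,\beta]$ of $[0,\beta^2]$ under $\psi$ lies in
$T^1$. By the real Koebe principle, the distortion of $\psi$ on $[0,\beta^2]$ is
at most some $D=D(\ka_0)$. So the derivative of $\log(y-v)$ with respect to
$\log x$ is at most $2D$, and $y-v\ge(\beta-v)(x/\beta)^{2D}$. Since $x$ and $y$
are both less than $\beta$, (\ref{exact}) gives
$$
e^{\varphi(x)}\ge\frac{2b_0}{b_0+b_1}\Bigl(\frac x\beta\Bigr)^{2D}.
$$

Thus $\varphi\ge\ka-2D\log^+(\beta/|x|)$ on $T^1$. As $\varphi\ge0$ elsewhere,
(\ref{kac}) yields $\nu(T^1)\le C(\la+P(b_N))$. Finally $|v|\le b_{N-1}$, so
$$
P(b_1)\le P(b_{N-1})+\nu(T^1)\log\frac{b_1}{|v|}.
$$
Apply Lemma~\ref{step} to $T^0$ and to $T^{N-1}$ to finish the proof. \qed

\subsection{The invariant measure near the critical point}

Absolute continuity is used only in this subsection. Write
$B(\delta)=(-\delta,\delta)$, and let $\ell_I(A)$ be the length of $A\subset I$
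with respect to $\omega_I$. Let $Y$ be a simple pull-back of $I$, and let
$A'\subset Y$ be a pull-back of the same order of an interval $A\subset I$. Then
\begin{equation}\label{fold}
\ell_Y(A')\le\ell_I(A)\ \text{ if }0\notin Y,\qquad
\ell_Y(A')\le C\sqrt{\ell_I(A)}\ \text{ if }\ell_I(A)\le3 .
\end{equation}
The first inequality is expansion of the Poincar\'e density. The second follows
from the first and a direct computation for the map $x\mapsto x^2$.

\begin{lem}\label{bc}
For each $\varepsilon>0$ there is $L$ with the following property. Suppose that
all the intervals $T^k$ are defined, and that $b_k\ge Lb_{k+1}$ for all $k\ge0$.
If $\delta\le b_1$, then every pull-back of $B(\delta)$ of positive order that
meets $B(\delta)$ has length at most $\varepsilon\delta$.
\end{lem}

\pf Let $k\ge1$, and let $A$ be a return domain of $T^k$. Pull back $T^{k-1}$ along
the orbit of $A$ up to its return. Any interval of this chain that meets $T^k$,
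other than the last, is contained in $T^k$. Hence the pull-back is simple and lies
in $T^k$. By (\ref{fold}),
\begin{equation}\label{small}
\ell_{T^k}(A)\le\varepsilon_1:=CL^{-1/2}.
\end{equation}

Now choose $k$ with $b_{k+1}<\delta\le b_k$, and write $\ell=\ell_{T^k}$. Let $Y$
be a pull-back as in the statement. It lies in a return domain of $T^k$. If
$\delta\ge b_k/2$, then (\ref{small}) gives $|Y|\le C\varepsilon_1\delta$.

Suppose $\delta<b_k/2$, so that $\ell(B(\delta))\le\min\{3,C\delta/b_k\}$. Let
$Y=Z_0,Z_1,\dots,Z_n=B(\delta)$ be the intervals of the chain of $Y$ that lie in
$T^k$. If $Z_i$, $i<n$, lies in a non-central return domain, then
$\ell(Z_i)\le C\varepsilon_1\ell(Z_{i+1})$ by (\ref{fold}) and (\ref{small}). If
this happens for all $i<n$, then $|Y|\le b_k\ell(Y)\le C\varepsilon_1\delta$.

Otherwise let $i<n$ be the least index with $Z_i\subset T^{k+1}$. Then
$\ell(Y)\le\ell(Z_i)$, and (\ref{fold}) gives
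$$
|Y|\le C|Z_i|\le Cb_{k+1}\sqrt{\ell(Z_{i+1})}.
$$
If $i+1<n$, this is at most $C\sqrt{\varepsilon_1}\,\delta$. If $i+1=n$, it is at
most $Cb_{k+1}\sqrt{\delta/b_k}\le CL^{-1/2}\delta$. \qed

\begin{prop}\label{bottom}
There is an absolute constant $L$ with the following property. If $c\in\Sc$,
$\nu=\nu_c$, and $b_k\ge Lb_{k+1}$ for all $k\ge0$, then $P(b_0)\le6\la$.
\end{prop}

\pf We choose a large constant $M\ge4$, then $\varepsilon$ so that
$\eta=\varepsilon M$ is small, and then $L$. Let $\nu_n$ be the average of the
first $n$ push-forwards of normalized Lebesgue measure on the invariant interval
of $f$. Then $\nu_n\to\nu$ weakly. Fix $\delta\le b_1/M$ and put $B=B(M\delta)$.

Call $s\ge1$ a \emph{bound time} for $x$ if $f^s(x)\in B(\delta)$ and $x$ lies in a
simple pull-back of $B$ of order $s$ that contains $0$. Let $\chi(x)$ be the
number of bound times for $x$. Suppose $f^j(z)\in B(\delta)$, and let $Y\ni z$ be
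the pull-back of $B$ of order $j$. If $f^j:Y\to B$ is a diffeomorphism, the
preimage of $B(\delta)$ takes up a fraction at most $C/M$ of $Y$, by
(\ref{fold}). If it is not, consider the last time $j-s<j$ at which the chain of
$Y$ contains $0$. Then $s$ is a bound time for $f^{j-s}(z)$. Averaging over $j$
gives
\begin{equation}\label{rec}
\nu_n(B(\delta))\le\frac CM\,\nu_n(B(M\delta))+\int\chi\,d\nu_n .
\end{equation}

By Lemma~\ref{bc}, $\chi(x)=0$ for $|x|\ge\eta\delta$. We claim that
\begin{equation}\label{count}
\chi(x)\le2+3\log\frac{\eta\delta}{|x|}\qquad\text{for }0<|x|<\eta\delta .
\end{equation}
Take $x>0$, let $s_1<\dots<s_u$ be bound times for $x$ with $u\ge2$, and put
$J_i=f^{s_i}([0,x])$. For $i<u$, the interval $J_i$ lies in a pull-back of $B$
that $f^{s_{i+1}-s_i}$ maps diffeomorphically onto $B$. This pull-back meets
$B(\delta)$, so it has length at most $\eta\delta$ by Lemma~\ref{bc}. In
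particular $J_i\subset B(2\delta)$, where $\omega_B\le8/(3M\delta)$.

Expansion of the Poincar\'e density now gives $|J_{i+1}|\ge2|J_i|$ for $i<u-1$. It
also gives $|J_1|\ge\frac38M\delta\,x^2/(\eta\delta)^2$. Indeed,
$f^{s_1}(x)=\psi(x^2)$, and the right endpoint of the domain of $\psi$ is at most
$(\eta\delta)^2$. Since $|J_{u-1}|\le\eta\delta$, we find
$2^{u-2}\le(\eta\delta/x)^2$. This proves (\ref{count}).

Let $S=\sup_{0<\delta\le b_1}\nu_n(B(\delta))/\sqrt\delta$. It is finite, because
$0$ is not periodic and so $\nu_n$ has a bounded density near $0$. For
$\delta\le b_1$,
$$
\int\log^+\frac\delta{|x|}\,d\nu_n=\int_0^\delta\nu_n(B(t))\,\frac{dt}t
\le2S\sqrt\delta .
$$
So (\ref{rec}) and (\ref{count}) give, for $\delta\le b_1/M$,
$$
\nu_n(B(\delta))\le\bigl(CM^{-1/2}+8\sqrt\eta\bigr)S\sqrt\delta
\le\tfrac12S\sqrt\delta ,
$$
provided $M$ is large and $\eta$ is small. The supremum defining $S$ can therefore
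be taken over $b_1/M\le\delta\le b_1$, and $S\le\sqrt{M/b_1}\,\nu_n(T^1)$. Letting
$n\to\infty$, we get $\nu(B(\delta))\le\sqrt{M\delta/b_1}\,\nu(T^1)$ for
$\delta\le b_1$. Hence $P(b_1)\le2\sqrt M\,\nu(T^1)$.

Increase $L$ so that $\log L\ge4\sqrt M$. The second inequality of
Lemma~\ref{step} gives $2P(b_1)\le\la+P(b_1)$. The first then gives
$P(b_0)\le6\la$. \qed

\subsection{Lower bounds for the exponent}

Let $W$ be a window of period $p$, and let $c\in W$. Suppose that
$\hat c=\sigma_W(c)$ lies in pieces $\De^1\supset\De^2\supset\dots\supset\De^k$.
The conjugacy of Theorem~\ref{ren}(b) carries the nice interval of $f_{\hat c}$
attached to $\De^l$ to a nice interval $(-t_l,t_l)$ of $f_c$. It preserves the
length and the type of each cascade. By (\ref{qs}) it preserves (\ref{ratio}), with
other constants, and it changes $1+\log(b_1/|v|)$ by a bounded factor.

Let $\nu$ be a measure as above, carried by the cycle of $p$ intervals of the
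renormalization, and put
$$
Q_l=\la+P(t_l).
$$
For $l<k$, let $\Gamma_l$ be the number (\ref{Gamma}) for $\hat c$ and $\De^l$ if
$l$ is a central level of $\hat c$, and let $\Gamma_l=1$ otherwise.

\begin{lem}\label{chain}
\begin{itemize}
\item[(a)] $Q_1\ge\ka/p$.
\item[(b)] $Q_l\le C\,\Gamma_l\,Q_{l+1}$ for $l<k$.
\item[(c)] If $\hat c\in\Pi(\De^k)$, then
$Q_k\ge\ka\sqrt{\diam\Pi(\De^k)}\,/p$.
\end{itemize}
\end{lem}

\pf (a) Let $F$ be the renormalization, acting on $[-\beta,\beta]$, and let
$\alpha$ be its orientation reversing fixed point. The multipliers of both fixed
points of $f_{\hat c}$ exceed $3/2$ in absolute value, and the conjugacy is
quasisymmetric. So $|F'|\ge1+\ka$ at $\pm\alpha$ and $\pm\beta$. By the minimum
principle for maps with negative Schwarzian derivative, $|F'(x)|\ge1+\ka$ for
$|\alpha|\le|x|\le\beta$. Theorem~\ref{ren}(b) and Koebe's theorem give
$|xF''(x)/F'(x)|\le C$ on $[-\beta,\beta]$. Hence
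$$
\log|F'(x)|\ge\ka-C\log^+(|\alpha|/|x|).
$$
Integrating over $[-\beta,\beta]$, which has measure $1/p$, we obtain
$\ka/p\le\la+CP(|\alpha|)$. The interval $(-|\alpha|,|\alpha|)$ is nice, and by
(P4) its central domain lies in $(-t_1,t_1)$. Now apply Lemma~\ref{step}.

(b) If $l$ is not a central level, use Lemma~\ref{step}. If it is, use
Lemma~\ref{sn} or Lemma~\ref{un}, together with Proposition~\ref{length}.

(c) Put $r_l=\dist(\hat c,\partial\De^l)$. We claim that
$\Gamma_l^2\le\ep_lr_l/r_{l+1}$ for $l<k$. If $l$ is not central, this holds because
$r_{l+1}\le\diam\De^{l+1}\le\ep_lr_l$ by (\ref{inside}). If $l$ is central, then
$\diam\Pi(\De^l)\le\ep_lr_l$ by (\ref{inside}), and
$\dist(\hat c,W(\De^l))\ge r_{l+1}$ by (P3). This proves the claim. Also
$\diam\Pi(\De^k)\le\ep_kr_k$ and $r_1\le1$. Multiplying,
$$
\diam\Pi(\De^k)\prod_{l<k}\Gamma_l^2\ \le\ \prod_{l\le k}\ep_l .
$$
By (a) and (b),
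$$
\frac\ka p\sqrt{\diam\Pi(\De^k)}\ \le\
C^k\Bigl(\prod_{l\le k}\ep_l\Bigr)^{1/2}Q_k .
$$
The factor in front of $Q_k$ is bounded uniformly in $k$, since
$\ep_l=Ce^{-\ka l}$. \qed

\begin{prop}\label{exponent}
Let $c\in W\cap\Sc$ have a recurrent critical point. Suppose that
$\hat c=\sigma_W(c)$ lies in $\Nc$ and has only finitely many central levels. If it
has none, then $\la(c)\ge\ka/p$. If the last one is $k$, then
$$
\la(c)\ \ge\ \frac\ka p\,\sqrt{\dist\bigl(\hat c,W(\De^k)\bigr)} .
$$
\end{prop}

\pf The endpoints of windows have non-recurrent critical points. So by (P3),
$\hat c$ lies in a piece of every level. Take $\nu=\nu_c$, and put $k=0$ if there
is no central level. For $l>k$, the interval $(-t_{l+1},t_{l+1})$ is the central
domain of $(-t_l,t_l)$. By (\ref{ratio}) there is an absolute constant $l_0$ such
that Proposition~\ref{bottom} applies to $(-t_l,t_l)$ for $l=\max\{k+1,l_0\}$. At
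most $l_0$ applications of Lemma~\ref{step} then give $Q_{k+1}\le C\la(c)$.

If $k=0$, conclude with Lemma~\ref{chain}(a). Otherwise parts (b) and (c) give
$$
\frac\ka p\sqrt{\diam\Pi(\De^k)}\ \le\ Q_k\ \le\ C\,\Gamma_k\,\la(c),
$$
which is the assertion. \qed

\begin{prop}\label{period}
A maximal window of period $q$ has length at most $Cq^{-2}$.
\end{prop}

\pf We may assume that the window is $W(\De^k)$ for a piece $\De^k$. Let $c$ be
either of its endpoints, let $c_*$ be its center, and write $\Pi=\Pi(\De^k)$. The
map $g_c$ has a fixed point $\beta\in T^1$ with $|v|\le\beta$ and
$g_c'(\beta)\ge1$. By (\ref{ratio}) and the real Koebe principle,
$g_c'(\beta)\le C$.

Let $\nu$ be the invariant measure on the orbit of $\beta$. This orbit has period
$q$ and meets $T$ only in $\beta$. Thus $0\le\la\le C/q$ and
$P(b_1)=q^{-1}\log(b_1/\beta)$. By Lemma~\ref{step} and Proposition~\ref{phase},
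$$
Q_k\le\frac Cq\Bigl(1+\log\frac{b_1}{|v|}\Bigr)
\le\frac Cq\Bigl(\frac{\diam\Pi}{|c-c_*|}\Bigr)^{1/2}.
$$
Lemma~\ref{chain}(c), applied with $p=1$, now gives $|c-c_*|\le Cq^{-2}$. \qed

\section{Proofs of the main theorems}

\noindent{\sc Proof of Theorem~\ref{B}.} By Theorem~\ref{ren}(a), we may apply
Proposition~\ref{cover} with $h=\sigma_W^{-1}$ and an absolute constant $K$. The
set $h(G)\subset J$ has measure at least $\ka\,m(J)$. Its parameters have no
attracting cycle, since $G\subset\Nc$. By Theorem~\ref{ae}, almost all of them are
stochastic with a recurrent critical point. These lie in no smaller window than
$W$, and Proposition~\ref{exponent} gives $\la(c)\ge\ka\sqrt s/p$ for each of
them. \qed

For a window $W$, let $\|W\|$ be the distance from its tip to its center.

\begin{lem}\label{size}
There is $\tau_1>0$ such that $\|W\|\le2\,p(W)^{-\tau_1}$ for all windows $W$.
\end{lem}

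\pf Let $W'$ be a subwindow of $W$ such that $\sigma_W(W')$ is a maximal window,
and put $q=p(W')/p(W)$. The map $\sigma_W$ sends the interval between the tip and
the center of $W'$ into $[-2,-1]$. By Proposition~\ref{period} the image has length
at most $Cq^{-2}$. Theorem~\ref{ren}(a) and (\ref{qs}) give
$$
\|W'\|/\|W\|\le\min\{1-\ka,\ Cq^{-2\tau}\}\le q^{-\tau_1}
$$
for a suitable $\tau_1>0$. Multiply these inequalities along the chain of windows
leading from $[-2,1/4]$ to a given one. \qed

Call $c_0$ \emph{admissible} if $\sigma_W(c_0)\le-5/4$ for $W=[-2,1/4]$ and for
every window $W$ containing $c_0$ in its interior. The parameters with
$\sigma_W(c)>-5/4$ have a non-repelling cycle and are not stochastic. So every
point of the closure of $\Sc$ is admissible.

\begin{lem}\label{local}
Let $c_0$ be admissible and $0<r\le1$. There are a window $W$ with
$\|W\|\ge r/2$, a point $a\in\Nc$ and a number $0<s\le1$ such that the interval
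$J=\sigma_W^{-1}(I(a,s))$ lies in $[c_0-r,c_0+r]$ and has length at least $\ka r$.
\end{lem}

\pf Consider $[-2,1/4]$ and the windows containing $c_0$ in their interior. They
are nested. By Lemma~\ref{size} there is a smallest one, $W$, with $\|W\|\ge r/2$.
If $\sigma_W(c_0)\in\Nc$, put $c_1=c_0$. If not, $c_0$ is interior to a subwindow
$W'$ with $\sigma_W(W')$ maximal, and $\|W'\|<r/2$. Being admissible, $c_0$ lies
between the tip and the center of $W'$. In this case let $c_1$ be the tip of $W'$.
In both cases $a=\sigma_W(c_1)\in\Nc$ and $|c_1-c_0|\le r/2$.

Let $s\le1$ be the largest number for which $J\subset[c_1-r/2,c_1+r/2]$. If $s<1$,
then $|J|\ge r/2$. If $s=1$, then $J=\sigma_W^{-1}[-2,d]$, and
$|J|\ge\ka\|W\|\ge\ka r/2$ by Theorem~\ref{ren}(a). \qed

\noindent{\sc Proof of Theorem~\ref{A}.} Take $W$, $a$, $s$ and $J$ from
Lemma~\ref{local}. By Theorem~\ref{B}, the interval $[c_0-r,c_0+r]$ contains a set
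of measure at least $\ka r$ of stochastic parameters with
$\la(c)\ge\ka\sqrt s/p(W)$. By (\ref{qs}) we have $\ka r\le|J|\le Cs^\tau$, and by
Lemma~\ref{size} we have $p(W)\le(4/r)^{1/\tau_1}$. So the theorem holds with
$\theta=1/(2\tau)+1/\tau_1$. \qed

\noindent{\sc Proof of Theorem~\ref{C}.} Let $\sigma(t)$ be the quadratic parameter
in the hybrid class of $f_t$. By Theorem~C of \cite{ALM}, there is an open set with
countable complement such that $\sigma$ is quasisymmetric on each compact interval
$J$ in it. By Theorem~A of \cite{AM2}, almost every $t$ for which $f_t$ has no
attracting cycle satisfies the Collet--Eckmann condition. Extend the inverse of
$\sigma|_J$ to a quasisymmetric homeomorphism $H$ of $\R$. Constants may now depend
on $H$.

Let $t_0$ and $r$ be as in the statement. A map with a non-repelling cycle is not
stochastic, so $c_0=\sigma(t_0)$ is admissible. Choose $r'\le1$ such that
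$H[c_0-r',c_0+r']$ lies in $[t_0-r,t_0+r]$ and has length at least $\ka r$. Apply
Lemma~\ref{local} to $c_0$ and $r'$, and then Proposition~\ref{cover} with
$h=H\circ\sigma_W^{-1}$. The quasisymmetry constant of $h$ does not depend on $W$.
By (\ref{qs}), the set $h(G)\subset[t_0-r,t_0+r]$ has measure at least $\ka r$. None
of its parameters has an attracting cycle, so almost all of them are
Collet--Eckmann. \qed

\end{document}
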